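\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{subsection}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem*{rmk}{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bbN}{{\mathbb N}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbL}{{\mathbb L}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\bD}{{\mathbf D}}
\newcommand{\sig}{\sigma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ol}{\overline}
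\newcommand{\Xv}{X^\vee}
\newcommand{\Tv}{T^\vee}
\newcommand{\arc}{[\![t]\!]}
\newcommand{\lp}{(\!(t)\!)}
\newcommand{\op}{{\rm op}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Loop space duality for dual toric varieties]
{Constructible-coherent duality for loop spaces of dual toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ and $\Xv$ be the affine toric varieties of a cone and its dual.
We prove that equivariant constructible sheaves on the formal loop space
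of $X$ are anti-equivalent to equivariant coherent sheaves on the derived
loop space of $\Xv$. This extends the unramified local equivalence of
relative Langlands duality to arbitrary toric singularities. We also prove
a version with arbitrary monodromy, and a global version on a curve.
\end{abstract}

\subjclass{14M25; 14D24, 14E18, 18F20}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Let $T$ be a complex torus with cocharacter lattice $N$, and let
$\Tv=\Spec k[N]$ be the dual torus over a ring $k$. The algebraic loops
$\C^*\to T$ form the group $N\times T$. A local system on this group is
an $N$-graded $k[N]$-module, that is, a quasi-coherent sheaf on
$\Tv\times B\Tv$. The latter stack is a loop space too, of a different
kind: it is the derived loop space $\cL Y=\Map(S^1,Y)$ of $Y=B\Tv$. So
duality of tori exchanges locally constant sheaves on algebraic loops
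with quasi-coherent sheaves on derived loops.

Now let $X\supset T$ be the affine toric variety of a pointed,
full-dimensional cone $\sig$, and let $\Xv=\Spec k[\sig\cap N]$ be the
toric variety of the dual cone. Braden and Lunts \cite{BL} constructed an
equivalence $K$ between mixed versions of the equivariant derived category
$D^b_T(X)$ and of a category of unipotently monodromic sheaves on $\Xv$.
Their functor is defined through combinatorial models of the two sides.
They asked for an intrinsic source of the duality, perhaps involving
filtered $D$-modules, and for an extension to toric varieties of the full
correspondence between local systems on $T$ and quasi-coherent sheaves on
$\Tv$ \cite[\S\S1.6--1.7]{BL}.

\subsection{}
We show that $X$ and $\Xv$ are dual at the level of their loop spaces.
Let $X\arc\subset X\lp$ be the spaces of formal arcs and formal loops in
$X$. For $\lambda\in N$ let $\delta_\lambda$ be the constant sheaf on the
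translate $t^\lambda X\arc$. We write $D_T(X\lp)$ for the derived category
of $T\arc$-equivariant constructible sheaves, and $D_u(X\lp)$ for its
non-equivariant, unipotently monodromic version. Both are defined by
pulling back from jet schemes; see \S\ref{formal}.

On the dual side let $\Coh$ denote complexes with bounded coherent
cohomology, and let $\Coh_u(\cL(\Xv/\Tv))$ consist of those supported
set-theoretically on the constant loops. Sheaves on $\Xv/\Tv$ will be
regarded as sheaves on $\cL\Xv/\Tv$ or $\cL(\Xv/\Tv)$ by direct image.

\begin{thm}\label{main}
Let $k$ be any field. There are canonical equivalences
\begin{align*}
\Phi\colon D_T(X\lp)^\op &\xrightarrow{\ \sim\ } \Coh(\cL\Xv/\Tv),\\
\Phi\colon D_u(X\lp)^\op &\xrightarrow{\ \sim\ } \Coh_u(\cL(\Xv/\Tv)).
\end{align*}
The weight $\mu$ part of $\Phi(F)$ is dual to the stalk of $F$ at $t^\mu$.
Translation by $t^\lambda$ corresponds to the shift of weights by
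$\lambda$, and $\Phi(\delta_0)=\cO_{\Xv}$.
\end{thm}

If $\Xv$ is smooth and $k=\C$, Koszul duality identifies
$\Coh(\cL\Xv/\Tv)$ with equivariant perfect complexes on the shifted
cotangent bundle $T^*[2]\Xv$. The first equivalence is then, up to
regrading and duality, the one predicted by the local conjecture of
Ben-Zvi, Sakellaridis and Venkatesh \cite{BSV}. The only smooth cases,
however, are the affine spaces. For other $X$ the maps between jet schemes
are not smooth, so it is not clear in advance that the $\Ext$ groups on the
left are even finite-dimensional.

\subsection{Arbitrary monodromy}
Let $LX$ be the space of algebraic maps $\C^*\to X$ whose image meets $T$.
It is stratified by the order at $t=0$, which is an element of $N$. Let
$LC(LX)$ be the category of complexes of sheaves whose cohomology is
locally constant on the strata, and let $LC_T(LX)$ be its equivariant
version. No condition is placed on stalks or monodromy.

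\begin{thm}\label{big}
For any commutative ring $k$ there are equivalences
\[LC(LX)\simeq\QCoh(\cL(\Xv/\Tv)),\qquad
LC_T(LX)\simeq\QCoh(\cL\Xv/\Tv).\]
They intertwine the two rotation actions of $S^1$. The first is linear
over the equivalence $\Loc(N\times T)\simeq\QCoh(\cL B\Tv)$.
\end{thm}

Thus the full correspondence for tori does extend to toric varieties,
once it is stated for loops.

\subsection{}
The category studied in \cite{BL} sits inside this picture. For a face
$\tau$ of $\sig$ let $U_\tau\subset X$ be the corresponding open subset.
The closure of the dual orbit is
$\Xv_\tau=\Spec k[\tau\cap N]\subset\Xv$.

\begin{cor}\label{embedding}
Let $k$ be a field and let $\ev\colon X\arc\to X$ be evaluation at $0$.
Then $\Phi\circ\ev^*$ is an anti-equivalence from $D^b_T(X)$ onto the
thick subcategory of $\Coh(\cL\Xv/\Tv)$ generated by the sheaves
$\cO_{\Xv_\tau}$. It sends $k_{U_\tau}$ to $\cO_{\Xv_\tau}$.
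\end{cor}

This is the matching of orbits which $K$ induces. Here it requires neither
a mixed structure nor a formality theorem, and it holds in every
characteristic. We also compute the Plancherel, or Coulomb branch, algebra
of $X$.

\begin{thm}\label{coulomb}
Let $k$ be a field and put $A=\cO(\Xv)$.
\begin{enumerate}
\item[(a)] The algebra $\bigoplus_\lambda\RHom_T(\delta_\lambda,\delta_0)$
is the higher Hochschild complex $\RHom_A(A\otimes S^2,A)$.
\item[(b)] Suppose $\operatorname{char}k=0$, and let $\C^*$ rotate loops.
The Rees algebra $\cD_\hbar$ of the ring of differential operators on
$\Xv$ is canonically a retract of the algebra
$\cA=\bigoplus_\lambda\Ext^*_{T\times\C^*}(\delta_\lambda,\delta_0)$.
\end{enumerate}
\end{thm}

In characteristic zero $A\otimes S^2=\Sym_A(\bbL_A[2])$ \cite{Pi}, so the
algebra in (a) consists of functions on the derived $T^*[2]\Xv$. By (b),
the formula $F\mapsto\bigoplus_\lambda\Ext^*_{T\times\C^*}
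(\delta_\lambda,\ev^*F)$ defines, with no choices, a functor from
$D^b_T(X)$ to graded $\cD_\hbar$-modules.

\subsection{}
There is a global counterpart. Let $C$ be a compact Riemann surface. Let
$\Bun_T^X$ be the space of $T$-bundles on $C$ with a section of the
associated $X$-bundle that lies generically in the open orbit. Consider the
projections
\[a\colon\Bun_T^X\to\Bun_T,\qquad
\pi\colon\Map(C,\Xv/\Tv)\to\Map(C,B\Tv),\]
where on the right $C$ stands for its homotopy type. Betti class field
theory \cite{BN2} identifies local systems on $\Bun_T$ with quasi-coherent
sheaves on $\Map(C,B\Tv)$.

\begin{thm}\label{global}
Let $k$ be a commutative ring. If $F\in\Loc(\Bun_T)$ corresponds to
$\cF$, there is a natural isomorphism
\[R\Gamma(\Bun_T^X,a^*F)\cong\RHom(\pi_*\cO,\cF).\]
\end{thm}

In the language of \cite{BSV}, the period of the open orbit of $X$ is
computed by the $L$-sheaf of $\Xv$.

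\subsection{}
For $X=\C$, a version of Theorems \ref{main} and \ref{big} is the Betti
Tate thesis of Gammage and Hilburn \cite{GH}, who compute both sides with
quivers. Hilburn and Raskin \cite{HR} had proved a de Rham version for
$X=\C$ which allows all ramification. Chen and Venkatesh \cite{CV} proposed
that relative Langlands duality should include singular spaces. Chen
\cite{Ch} proved that dual affine toric varieties have matching periods and
$L$-functions over function fields, and Theorem \ref{global} is a
sheaf-theoretic form of that identity. As in \cite{Ch}, our basic object is
the constant sheaf on the arc space, rather than the intersection complex
studied in \cite{BNS}. We know of no earlier local equivalence of
categories for singular toric varieties.

The proof has two steps. The first is to sort the zeros of a polynomial
loop by their distance from the origin, which exhibits $LX$ as a bar
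construction. This uses the configuration space models of Milgram \cite{Mi}
and McCord \cite{Mc}, and is close in spirit to the flow categories of
\cite{CJS}. The second is to compare polynomial loops with jets. Spaces of
divisors are known to model formal neighborhoods of nondegenerate arcs
\cite{Dr,BNS}. We need a statement about cohomology which also covers the
degenerate arcs, and we obtain it from the dynamics of loop rotation.

\subsection{What remains open}
We treat non-unipotent monodromy only on polynomial loops, and we do not
treat wild ramification. Nor do we rederive the graded equivalence $K$.
For smooth spherical varieties, Braverman, Finkelberg and Travkin
\cite{BFT} deduce a $2$-periodic Koszul duality from the local conjecture
by localizing with respect to loop rotation. Together with the relation
between derived loop spaces and $D$-modules \cite{BN1,Pr}, the same
procedure should lead from $\Phi$ to $K$.

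\subsection{}
Section 2 describes sheaves on derived loop spaces as functors. Section 3
does the same for polynomial loops and proves Theorem \ref{big}. The
comparison with jets is in Section 4, and the other results stated above
are deduced in Section 5. Three technical lemmas are proved in Section 6.

\section{Derived loop spaces of toric varieties}

\subsection{Conventions}
Derived categories are stable $\infty$-categories, and limits and colimits
of categories are taken in that sense. For a homotopy type $B$ put
$\Loc(B)=\Fun(B,D(k))$. For a semialgebraic set this is the category of
complexes with locally constant cohomology. The constant sheaf on a locally
closed subset $W$, extended by zero, is denoted $k_W$.

Let $M$ be the dual lattice of $N$, and put $Q=\sig\cap N$. Fix generators
$m_1,\dots,m_r$ of the monoid $\sig^\vee\cap M$. A point $f$ of $X$ with
values in a ring is given by its coordinates $f_j=\chi^{m_j}(f)$, which
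satisfy finitely many binomial equations. An element $\nu\in Q$ defines a
map $\C\to X$, written $z\mapsto z^\nu$, and $X$ is a commutative monoid.
For a face $\tau$ put $Q_\tau=\tau\cap N$, and let $N_\tau$ be the group it
generates.

We make $N$ a partially ordered set: $\lambda\le\mu$ if
$\mu-\lambda\in Q$. Its intervals are finite. An {\em ideal} is a finite
union of translates of $Q$. Every upward closed subset of $Q$ is an ideal,
since $Q$ is finitely generated. A subset $S\subset N$ is {\em convex} if
it contains every interval whose endpoints it contains. In that case we
have a graded $k[Q]$-module $k[S]$ with basis $x^\mu$, $\mu\in S$, in which
products falling outside $S$ are zero.

\subsection{Divisors}\label{divisors}
For a finite simplicial set $\Sigma$, let $Q[\Sigma]$ be the realization of
the simplicial monoid $[q]\mapsto Q^{\Sigma_q}$. It is the space of finite
sums $\sum\nu_i[z_i]$ with $\nu_i\in Q$ and $z_i\in|\Sigma|$ \cite{Mc}. It
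is the disjoint union of the compact spaces $Q[\Sigma]_\nu$ of divisors of
degree $\sum\nu_i=\nu$. Define $N[\Sigma]$ in the same way. By the
Dold--Thom theorem \cite{DT}, $\pi_iN[\Sigma]=H_i(\Sigma;N)$. In
particular, if $S^1\subset\C$ is the unit circle, then
\begin{equation}\label{dt}
(\deg,s)\colon N[S^1]\to N\times T,\qquad
s\bigl(\textstyle\sum\nu_i[z_i]\bigr)=\prod z_i^{\nu_i},
\end{equation}
is a homomorphism and a homotopy equivalence.

The simplicial ring $k[Q^{\Sigma_\bullet}]=k[Q]^{\otimes\Sigma_\bullet}$ is
the derived tensor product $k[Q]\otimes\Sigma$, because $k[Q]$ is flat over
$k$. Therefore
\begin{equation}\label{functions}
\cO(\Map(\Sigma,\Xv))=k[Q]\otimes\Sigma=C_*(Q[\Sigma];k)
\end{equation}
as $N$-graded algebras.

\subsection{Sheaves as functors}
Regard the poset $N$ as a symmetric monoidal category under addition, and
put
\[N\otimes\Sigma=\colim_{[q]\in\Delta^\op}N^{\Sigma_q}.\]
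Addition gives a functor $N\otimes\Sigma\to N$.

\begin{prop}\label{spectral}
There is an equivalence, natural in $\Sigma$,
\[\Fun(N\otimes\Sigma,D(k))\simeq\QCoh(\Map(\Sigma,\Xv/\Tv)).\]
Restriction of functors along $N\otimes\Sigma\to N$ corresponds to direct
image from the constant maps. Likewise
$\Loc(N[\Sigma])\simeq\QCoh(\Map(\Sigma,B\Tv))$, and the first equivalence
is linear over the second.
\end{prop}

\begin{proof}
A graded $k[Q]$-module is the same as a functor on $N$, and the tensor
product of modules is Day convolution. So
$\Fun(N,D(k))=\QCoh(Y)$ as symmetric monoidal categories, where
$Y=\Xv/\Tv$. The stack $Y$ is perfect: it has affine diagonal, and its line
bundles are compact generators. For a perfect stack and a finite simplicial
set, \cite[Corollary 4.12]{BFN} states that
\[\QCoh(\Map(\Sigma,Y))=\QCoh(Y)\otimes\Sigma
=\colim_q\QCoh(Y)^{\otimes\Sigma_q},\]
the colimit being taken in presentable $k$-linear categories. The
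assignment $\cC\mapsto\Fun(\cC,D(k))$, made covariant by left Kan
extension, preserves colimits and takes products to tensor products. This
gives the equivalence. Naturality for $\Sigma\to pt$ matches left Kan
extension with restriction to the constant maps, and hence matches their
right adjoints. The same argument applies to $B\Tv$, with $N$ discretely
ordered, and it is compatible with the map $Y\to B\Tv$.
\end{proof}

\begin{lemma}\label{cohgen}
Let $k$ be a field. Each of $\Coh(\cL\Xv/\Tv)$ and $\Coh_u(\cL(\Xv/\Tv))$
is generated under shifts and cones by the sheaves $k[I]$, for $I\subset N$
an ideal.
\end{lemma}

\begin{proof}
Take cohomology sheaves, and filter them by powers of the ideal of the
constant loops. This reduces us to finitely generated graded
$k[Q]$-modules. The graded primes of $k[Q]$ correspond to the faces of
$\sig$, so such a module has a finite filtration with quotients
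$k[\lambda+Q_\tau]$. Finally, $\lambda+Q_\tau$ is the complement of the
ideal $\lambda+(Q\setminus\tau)$ in the ideal $\lambda+Q$.
\end{proof}

\section{Locally constant sheaves on polynomial loops}

\subsection{}
An element $f\in LX$ is a rational map to $T$ whose order at each point of
$\C^*$ lies in $Q$. Let $\ord f\in N$ be its order at $0$, and let
$\deg f\in N$ be minus its order at $\infty$. For $\lambda\le\mu$ put
\[L_{\lambda,\mu}=\{f\in LX\mid \lambda\le\ord f,\ \deg f\le\mu\}.\]
This is a closed subvariety of the space of tuples $(f_j)$ of nonzero
Laurent polynomials with exponents between $\la m_j,\lambda\ra$ and
$\la m_j,\mu\ra$. The torus $T$ acts on it freely and properly. We give
$LX=\bigcup L_{\lambda,\mu}$ the direct limit topology.

For $S\subset N$ put $LX_S=\{f\mid\ord f\in S\}$. The sets $LX_{\{\lambda\}}$
are the strata. For a stratified semialgebraic set $Y$, let $LC(Y)$ be the
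category of complexes of sheaves of $k$-modules whose cohomology is locally
constant on the strata. We define
\[LC(LX)=\lim LC(L_{\lambda,\mu}),\qquad
LC_T(LX)=\lim LC(L_{\lambda,\mu}/T),\]
with limits taken along the restriction functors.

\subsection{A bar construction}\label{barsection}
The monoid $Q[S^1]$ acts on $N\times T$ through \eqref{dt}. Let
$B_\bullet$ be the bar construction of this action, the simplicial space
with
\[B_p=(N\times T)\times Q[S^1]^p.\]
Since $\sig$ is pointed, a sum of nonzero divisors is nonzero. So
$B_\bullet$ is obtained by freely adding degeneracies to its nondegenerate
part. That part is the disjoint union, over chains
$c=(\lambda_0<\dots<\lambda_p)$ in $N$, of the semialgebraic sets
\[B_c=T\times\prod_{i=1}^pQ[S^1]_{\lambda_i-\lambda_{i-1}}.\]
The face maps are as follows. Deleting $\lambda_0$ sends
$(g,D_1,\dots,D_p)$ to $(g\,s(D_1),D_2,\dots,D_p)$, deleting $\lambda_p$
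omits $D_p$, and deleting any other $\lambda_i$ adds $D_i$ to $D_{i+1}$.

Thus $|B_\bullet|$ is glued from the spaces $B_c\times\Delta^c$, where
$\Delta^c$ is the simplex with vertex set $c$. We stratify it by the map
$\min\colon\Delta^c\to c$, which sends a point to the least vertex with
nonzero barycentric coordinate.

\begin{prop}\label{bar}
There is a $T$-equivariant stratified homeomorphism
$|B_\bullet|\to LX$. It identifies $L_{\lambda,\mu}$ with the part indexed
by chains in the interval $[\lambda,\mu]$.
\end{prop}

\begin{proof}
For $D=\sum\nu_i[z_i]\in Q[S^1]$ and $0\le\rho\le1$ put
\[\varphi_{\rho,D}(t)=\prod_i(1-\rho+\rho z_it)^{\nu_i}.\]
This is multiplicative in $D$, and $\varphi_{0,D}=1$, while
$\varphi_{1,D}=s(D)t^{\deg D}$. For a point
$(b_0,\dots,b_p)\in\Delta^c$ put $\rho_i=b_i+\dots+b_p$. Define
$B_c\times\Delta^c\to LX$ by
\[(g,D_1,\dots,D_p;b)\mapsto
g\,t^{\lambda_0}\prod_{i=1}^p\varphi_{\rho_i,D_i}(t).\]
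These maps are continuous and semialgebraic. The three properties of
$\varphi$ say that they are compatible with the three kinds of face maps.

On the interior of $\Delta^c$ we have $1>\rho_1>\dots>\rho_p>0$, and the
resulting loop has order $\lambda_0$ and degree $\lambda_p$. The root
$-(1-\rho)/\rho z$ runs once through $\C^*$ as $(\rho,z)$ runs through
$(0,1)\times S^1$. A loop is determined by its lowest term
$g\,t^{\lambda_0}$ and its divisor on $\C^*$, and the divisor splits
uniquely according to absolute value. So the chains in $[\lambda,\mu]$ give
a continuous bijection onto $L_{\lambda,\mu}$. It is proper, since
$B_c/T$ is compact and $T$ acts properly on the target. Hence it is a
homeomorphism.
\end{proof}

\subsection{Sheaves on the bar construction}
Let $\cE$ be the $\infty$-category presented by $B_\bullet$, namely the
homotopy coend of $B_p\times[p]$. Equivalently, it is glued from the
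categories $B_c\times c$, where $B_c$ is viewed as an $\infty$-groupoid and
$c$ as an ordered set. Define $\cE_T$ in the same way from $B_\bullet/T$.
Both categories map to the poset $N$. The following lemma is proved in
\S\ref{proofs}.

\begin{lemma}\label{descent}
Let $p\colon Y'\to Y$ be a proper surjective semialgebraic map, and $F$ a
sheaf on $Y$. If $p^*F$ is locally constant, so is $F$.
\end{lemma}

\begin{prop}\label{exit}
Taking stalks gives equivalences
\[LC(LX)\simeq\Fun(\cE^\op,D(k)),\qquad
LC_T(LX)\simeq\Fun(\cE_T^\op,D(k)).\]
For $S$ convex, $k_{LX_S}$ corresponds to the pullback of the functor on
$N^\op$ which is constant with value $k$ on $S$ and zero elsewhere.
\end{prop}

\begin{proof}
Consider first a product $B\times\Delta^c$ with $B$ semialgebraic.
Complexes which are locally constant over each open face of $\Delta^c$ are
the same as functors from the poset of faces to $\Loc(B)$; compare
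\cite[\S8.1]{KS}. Such a complex lies in $LC(B\times\Delta^c)$ exactly when
the functor inverts the inclusions of faces with the same least vertex.
The map $\min$ from faces to $c^\op$ has the fully faithful right adjoint
$\lambda\mapsto\{\mu\in c\mid\mu\ge\lambda\}$, so it is the localization at
these inclusions. Pullback along $\min$ is therefore an equivalence
\begin{equation}\label{cell}
\Fun(c^\op,\Loc(B))\simeq LC(B\times\Delta^c),
\end{equation}
natural in $B$ and $c$.

Now let $\cK$ be a finite simplicial complex of chains. Let
$B=(B_c)_{c\in\cK}$ be the diagram of \S\ref{barsection}, or its quotient
by $T$, or a constant diagram. Glue the spaces $B_c\times\Delta^c$ into
$Y(\cK,B)$, and the categories $B_c\times c$ into $\cE(\cK,B)$. Restriction
and \eqref{cell} give a functor
\[LC(Y(\cK,B))\to\lim_{c'\subset c}LC(B_c\times\Delta^{c'})
=\Fun(\cE(\cK,B)^\op,D(k)).\]
We show that it is an equivalence by induction on the size of $\cK$. If $c$
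is a maximal simplex, then $Y=Y(\cK,B)$ is the pushout of
\[Y(\cK\setminus\{c\},B)\longleftarrow B_c\times\partial\Delta^c
\longrightarrow B_c\times\Delta^c,\]
and $\cE(\cK,B)$ is the corresponding pushout of categories. The map
$B_c\times\Delta^c\to Y$ is proper, and is a homeomorphism over the
complement of the closed set $Y(\cK\setminus\{c\},B)$. By recollement and
proper base change, the derived category of sheaves on $Y$ is the fiber
product of those of the three spaces displayed. Lemma \ref{descent},
applied over each stratum, shows that the same is true of $LC(Y)$. The
inductive hypothesis covers the first two spaces, and \eqref{cell} covers
the third.

Passing to the limit over the intervals $[\lambda,\mu]$ proves the first
statement. The second follows from naturality for the map from $B$ to the
constant one-point diagram.
\end{proof}

\begin{prop}\label{identify}
We have $\cE\simeq N\otimes S^1$, and there are equivalences
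\[\Fun(\cE,D(k))\simeq\QCoh(\cL(\Xv/\Tv)),\quad
\Fun(\cE_T,D(k))\simeq\QCoh(\cL\Xv/\Tv).\]
In both cases, pullback of functors from $N$ corresponds to direct image
from $\Xv/\Tv$.
\end{prop}

\begin{proof}
By \eqref{dt}, $B_\bullet$ is levelwise equivalent to the simplicial space
$N[S^1]\times Q[S^1]^\bullet$. This is the realization in $q$ of the
bisimplicial set
\[N^{S^1_q}\times(Q^{S^1_q})^p,\]
which for fixed $q$ is the nerve of the poset $N^{S^1_q}$. Exchanging the
two colimits gives $\cE\simeq N\otimes S^1$, and Proposition
\ref{spectral} applies.

The simplicial space $B_\bullet/T$ is the nerve of the topological category
with object set $N$ and $\Hom(\lambda,\mu)=Q[S^1]_{\mu-\lambda}$. Functors
from it to $D(k)$ are $N$-graded modules over $C_*(Q[S^1];k)$. By
\eqref{functions} these are the quasi-coherent sheaves on $\cL\Xv/\Tv$.
Pullback from $N$ is restriction of scalars along
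$C_*(Q[S^1];k)\to k[Q]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{big}]
The map $\lambda\mapsto-\lambda$ is a symmetric monoidal isomorphism
$N^\op\cong N$, so it identifies $\cE^\op$ with $\cE$. It also identifies
$\cE_T^\op$ with $\cE_T$. Now combine Propositions \ref{exit} and
\ref{identify}. The group $(N\times T)\rtimes S^1$ acts on $B_\bullet$, by
translating the first factor and rotating, and the map of Proposition
\ref{bar} is equivariant. The equivalences above are natural in the
diagram $B$, also after multiplying it by a power of this group. This gives
the two compatibilities, since an action of the group $N\times T$ is the
same as an action of the monoidal category $\Loc(N\times T)$.
\end{proof}

\subsection{Unions of strata}\label{unions}
Let $S\subset N$ be convex. Its {\em core} is
\[LX^c_S=\{f\in LX\mid\ord f\in S,\ \deg f\in S\},\]
the part of $|B_\bullet|$ indexed by chains in $S$. It is an equivariant
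deformation retract of $LX_S$: scale the barycentric coordinates at the
vertices outside $S$ down to zero, and renormalize. Let $P_q(S)$ be the
subposet of $N^{S^1_q}$ consisting of tuples whose sum lies in $S$. The
proof of Proposition \ref{identify} gives a natural weak homotopy
equivalence
\begin{equation}\label{homotopytype}
LX_S\simeq LX_S^c\simeq\colim_q|P_q(S)|.
\end{equation}

Let $\tau$ be a face of $\sig$. We use a bar for images in
$\ol N=N/N_\tau$. The toric variety $\ol X$ of the cone $\ol\sig$ has as
coordinates the $f_j$ with $m_j\in\tau^\bot$. There is a projection
$X\to\ol X$, and a section which sets the other coordinates to zero. Fix
$\nu\in N$ in the relative interior of $\tau$. Then
$N_\tau=Q_\tau-\bbN\nu$, and the preimage of $\ol\sig\cap\ol N$ in $N$ is
$Q-\bbN\nu$. In particular $\ol Q=\ol\sig\cap\ol N$.

\begin{lemma}\label{collapse}
If $S$ and $\ol S$ are convex and $S+Q_\tau=S$, then the projection
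$LX_S\to L\ol X_{\ol S}$ is a weak homotopy equivalence.
\end{lemma}

\begin{proof}
By \eqref{homotopytype} it is enough to treat the map of posets
$P_q(S)\to P_q(\ol S)$. The inclusion of $P_q(S-j\nu)$ in
$P_q(S-(j+1)\nu)$ is a homotopy equivalence. Indeed, adding $\nu$ to the
first coordinate is a monotone map in the other direction, and it increases
every element. The union of these posets is $P_q(S+N_\tau)$, the full
preimage of $P_q(\ol S)$.

Take $x\in P_q(S+N_\tau)$. If $\ol y\le\ol x$, then
$y\le x+j(\nu,\dots,\nu)$ for large $j$. So the poset of all
$y\in P_q(S+N_\tau)$ with $\ol y\le\ol x$ is directed, and hence
contractible. Quillen's Theorem A completes the proof.
\end{proof}

\section{Constructible sheaves on formal loops}

From here until \S\ref{globalsection}, $k$ is a field.

\subsection{The categories}\label{formal}
Let $J_nX=X(\C[t]/t^n)$, so that $X\arc=\lim J_nX$. The translate
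$t^\lambda X\arc$ is defined by $\ord f_j\ge\la m_j,\lambda\ra$ for all
$j$, where $\ord0=\infty$. The ind-scheme $X\lp$ is the union of these
translates, and each is a finitely presented closed subscheme of the larger
ones. For an ideal $I$ put
\[Z_I=\bigcup_{\lambda\in I}t^\lambda X\arc.\]
Finitely many $\lambda$ suffice in this union. If $I\subset Q$ and $n$ is
large, the same inequalities define a closed subset $Z_{I,n}\subset J_nX$
whose preimage is $Z_I$.

If $Y$ is a cofiltered limit of affine schemes $Y_\alpha$ of finite type,
put $\bD(Y)=\colim D^b_c(Y_\alpha(\C);k)$, the colimit being taken along
inverse images. It does not depend on the presentation. Direct image under
a finitely presented closed embedding is fully faithful. In the presence of
a torus action there is an equivariant version $\bD_T(Y)$.

\begin{defn}
The category $D_u(X\lp)$ is the thick subcategory of
$\lim_\lambda\bD(t^\lambda X\arc)$ generated by the sheaves $k_{Z_I}$. The
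category $D_T(X\lp)$ is defined in the same way using $\bD_T$.
\end{defn}

Morphisms between two objects can be computed on any translate of $X\arc$
which contains their supports. The next lemma shows that no equivariant
sheaves have been left out. It rests on the description of the
$T\arc$-orbits due to Ishii \cite{Is}, and is proved in \S\ref{proofs}.

\begin{lemma}\label{allsheaves}
\begin{enumerate}
\item[(a)] The preimage in $X\arc$ of a closed $J_nT$-stable subset of
$J_nX$ is $Z_I$, where $I$ is the set of $\mu\in Q$ for which it contains
$t^\mu$.
\item[(b)] The inverse image of any $J_nT$-equivariant constructible
complex on $J_nX$ lies in $D_T(X\lp)$.
\end{enumerate}
\end{lemma}

\subsection{Jets and polynomial loops}
We will use a standard fact about attractors, in the sense of Conley
\cite{Co}. A proof is included in \S\ref{proofs}.

\begin{lemma}\label{conley}
Consider a flow on a locally compact metric space $\cV$, and a compact
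invariant subset $K$. Suppose that every forward orbit converges to a point
of $K$, and that every backward orbit outside $K$ leaves each compact
subset of $\cV$. Then $H^*(\cV;k)\to H^*(K;k)$ is an isomorphism in sheaf
cohomology.
\end{lemma}

\begin{thm}\label{compare}
Let $I,I'\subset Q$ be ideals. Put $S=I\setminus I'$ and
$W_n=Z_{I,n}\setminus Z_{I',n}$. For all sufficiently large $n$, the
truncation map $LX_S\to W_n$ induces isomorphisms on cohomology and on
$T$-equivariant cohomology.
\end{thm}

\begin{proof}
The map is equivariant, so it is enough to treat ordinary cohomology.

\smallskip\noindent{\it Step 1.}
The complement of $Z_{I',n}$ is a finite union of open sets of the form
\[V_n=\{f\in J_nX\mid\ord f_j\le a_j\text{ for }j\in J\},\]
where $J\subset\{1,\dots,r\}$ and the $a_j\ge0$ do not depend on $n$.
Intersections of such sets have the same form. By Mayer--Vietoris we may
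assume that
\[W_n=Z_{I,n}\cap V_n,\qquad
S=\{\mu\in I\mid\la m_j,\mu\ra\le a_j\text{ for }j\in J\}.\]

\smallskip\noindent{\it Step 2.}
Put $m=\sum_{j\in J}m_j$ and $\tau=\sig\cap m^\bot$, and use the notation
of \S\ref{unions}. The ideal $\ol I$ and the bounds $a_j$ define a subset
$\ol W_n\subset J_n\ol X$, and the corresponding subset of $\ol N$ is
$\ol S$. The cocharacter $\nu$ fixes the $f_j$ with $m_j\in\tau^\bot$,
which include those with $j\in J$, and contracts the others to zero. This
is a deformation retraction of $W_n$ onto $\ol W_n$. So the projection
$W_n\to\ol W_n$ is a homotopy equivalence. By Lemma \ref{collapse},
$LX_S\to L\ol X_{\ol S}$ is a weak homotopy equivalence. Replacing $X$ by
$\ol X$, we may assume that $m$ is in the interior of $\sig^\vee$. Then $S$
is finite.

\smallskip\noindent{\it Step 3.}
Choose $e$ such that $em-m_j\in\sig^\vee$ for all $j$, and put
$d=e\sum_{j\in J}a_j$. On $W_n$ each $f_j$ divides $\chi^m(f)^e$, so
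$\ord f_j\le d$ as soon as $n>d$. Take $n$ larger than $d$ times the degree
of each binomial equation of $X$. For $f\in W_n$ the two sides of each
equation are then nonzero modulo $t^n$. Hence $m_j\mapsto\ord f_j$ extends
to a homomorphism of monoids. That is, $\ord f_j=\la m_j,\mu\ra$ for a
unique $\mu\in Q$, and this $\mu$ lies in $S$.

Let $\cV$ be the image of $W_n$ in $\prod_j\bbP(\C[t]/t^n)$. It consists of
the tuples which satisfy the conditions on orders, and for which the two
sides of each binomial equation are proportional. Indeed, such a tuple
satisfies the equations exactly once the lowest coefficient of each $f_j$
is scaled to $1$. So $\cV$ is locally closed. The constants of
proportionality are continuous, and the subgroup of $(\C^*)^r$ which
preserves them is $T$. Thus $W_n\to\cV$ is a principal $T$-bundle.

\smallskip\noindent{\it Step 4.}
Consider the flow $f(t)\mapsto f(\exp(-s)\,t)$ on $\cV$. Represent each
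$f_j$ by a polynomial of degree less than $n$. In the product of projective
spaces, the limits of the orbit as $s\to+\infty$ and $s\to-\infty$ are
\[([t^{\ord f_j}])_j\quad\text{and}\quad([t^{\deg f_j}])_j.\]
The first is the image of some $t^\mu$ with $\mu\in S$. Let $K\subset\cV$
be the set of points for which the second also lies in $\cV$. This means
that $\deg f_j=\la m_j,\mu'\ra$ for some $\mu'\in S$. These degrees are at
most $d$, so the binomial equations then hold in $\C[t]$, and not only
modulo $t^n$. It follows that $K$ is the image of the core $LX_S^c$. The
core maps injectively to $W_n$, and $LX^c_S/T$ is compact because $S$ is
finite. Hence $K\cong LX_S^c/T$.

Lemma \ref{conley} now gives $H^*(\cV)\cong H^*(K)$. Comparing the Leray
spectral sequences of the two $T$-bundles, we get
$H^*(W_n)\cong H^*(LX^c_S)$. Since $LX_S$ retracts onto its core, the
theorem follows.
\end{proof}

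\begin{rmk}
For $X=\C$ and $S=\{0,\dots,a\}$, Step 4 retracts the complement of
$\bbP^{n-a-2}$ in $\bbP^{n-1}$ onto $\bbP^a$. In general $W_n$ is singular
and contains jets which do not lift to arcs. The argument shows that these
jets do not affect the cohomology.
\end{rmk}

\section{The duality functor}

\subsection{Proof of Theorem \ref{main}}
Inverse image along the maps $L_{\lambda,\mu}\to t^\lambda X\arc$ takes
$k_{Z_I}$ to $k_{LX_I}$. So it defines exact functors
\begin{equation}\label{restriction}
D_u(X\lp)\to LC(LX),\qquad D_T(X\lp)\to LC_T(LX).
\end{equation}

\begin{prop}
The functors \eqref{restriction} are fully faithful.
\end{prop}

\begin{proof}
They commute with translations, so we need only consider the generators
$k_{Z_I}$ with $I\subset Q$. In the first argument of $\Hom$ we may use
instead the sheaves $k_V$, where $V=X\arc\setminus Z_{I'}$. These generate
the same subcategory, since $I'$ may be empty. As $V$ is open in $X\arc$,
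\[\Ext^*(k_V,k_{Z_I})=\colim_nH^*(Z_{I,n}\setminus Z_{I',n}).\]
For the same reason, the corresponding group in $LC(LX)$ is
$H^*(LX_{I\setminus I'})$. The map between them is an isomorphism by
Theorem \ref{compare}. The equivariant case is identical.
\end{proof}

By Proposition \ref{exit}, $D_u(X\lp)$ is now a full subcategory of
$\Fun(\cE^\op,D(k))$. Its objects take values in complexes with
finite-dimensional total cohomology. On such functors, dualizing the values
is a fully faithful contravariant functor to $\Fun(\cE,D(k))$. Composing
with Proposition \ref{identify} gives a fully faithful exact functor
\[\Phi\colon D_u(X\lp)^\op\to\QCoh(\cL(\Xv/\Tv)).\]
The last sentences of these two propositions show that
\begin{equation}\label{values}
\Phi(k_{Z_I\setminus Z_{I'}})=k[I\setminus I'].
\end{equation}
Hence the image of $\Phi$ lies in the thick subcategory $\Coh_u$, and it is
all of $\Coh_u$ by Lemma \ref{cohgen}. Using $\cE_T$ in place of $\cE$ gives
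the other equivalence. The statements about stalks and translations hold by
construction, and $\Phi(\delta_0)=k[Q]$ is a case of \eqref{values}. \qed

\subsection{Proof of Corollary \ref{embedding}}
The stabilizers of points of $X$ are connected. So $D^b_T(X)$ is generated
by the sheaves $k_{U_\tau}$, and also by the constant sheaves on orbit
closures $Z$. We have
\[\Ext^*_T(k_{U_\tau},k_Z)=H^*_T(U_\tau\cap Z).\]
The preimage of $U_\tau\cap Z$ in $J_nX$ retracts equivariantly onto the
constant jets, by $f(t)\mapsto f(\epsilon t)$ with $\epsilon\to0$. Hence
$\ev^*$ is fully faithful. By Lemma \ref{allsheaves}(a) the preimage of
$U_\tau$ is $Z_Q\setminus Z_{Q\setminus\tau}$, so \eqref{values} gives
$\Phi(\ev^*k_{U_\tau})=k[Q_\tau]$. \qed

\subsection{Proof of Theorem \ref{coulomb}}
In both parts the product is given by translating and composing. We take
the order opposite to composition, so that the algebras act on the left on
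duals of stalks.

For (a), Theorem \ref{main} identifies $\RHom_T(\delta_\lambda,\delta_0)$
with the weight $-\lambda$ part of $\RHom_{A\otimes S^1}(A,A)$. The sphere
is the union of two discs along a circle, so
$A\otimes_{A\otimes S^1}A=A\otimes S^2$. Adjunction gives the result.

For (b), let $u_1,\dots,u_l$ be the primitive generators of the rays of
$\sig^\vee$. For $\lambda\in N$ put
\[P_\lambda=\prod_{i=1}^l\ \prod_{0\le j<\la u_i,\lambda\ra}(u_i-j\hbar)
\ \in\ R=\Sym(M\otimes k)[\hbar].\]
For $P\in R$ let $x^{-\lambda}P$ be the operator
$x^\mu\mapsto P(\hbar\mu,\hbar)\,x^{\mu-\lambda}$. Musson's description of
the differential operators on a toric variety \cite{Mu} states that
\[\cD_\hbar=\bigoplus_\lambda x^{-\lambda}\,RP_\lambda,\]
as an algebra of operators on $k[Q][\hbar]$.

Let $G=T\times\C^*$ act by $(g,z)f(t)=g\,f(z^{-1}t)$. Then
$H^*_G(X\arc)=R$, and restriction to the orbit of $t^\mu$ is
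$P\mapsto P(\hbar\mu,\hbar)$. A class
$\alpha\in\Ext^*_G(\delta_\lambda,\delta_0)$ is a class in the equivariant
cohomology of $X\arc$ with supports in $t^\lambda X\arc$. Forgetting the
supports gives a polynomial $P_\alpha\in R$. It vanishes at $(\mu,1)$ for
all $\mu\in Q\setminus(\lambda+Q)$. These $\mu$ are Zariski dense in each
hyperplane $u_i=j$ with $0\le j<\la u_i,\lambda\ra$, so $P_\lambda$ divides
$P_\alpha$. The operator $x^{-\lambda}P_\alpha$ is the action of $\alpha$
on the duals of the stalks at the points $t^\mu$. Therefore
$\alpha\mapsto x^{-\lambda}P_\alpha$ is an algebra homomorphism
$\cA\to\cD_\hbar$.

Now let $T$ act on $\C^l$ with weights $u_i$, and let $\cA'$ be the algebra
defined like $\cA$ from the translates of $\C^l\arc$. (This is an abelian
Coulomb branch algebra \cite{BrFN}.) The intersection of
$t^\lambda\C^l\arc$ with $\C^l\arc$ is a linear subspace whose normal
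weights are the factors of $P_\lambda$. So the $\lambda$-summand of $\cA'$
is free over $R$ on a Thom class, whose image in $R$ is $P_\lambda$. The
map $X\to\C^l$ given by the $\chi^{u_i}$ is finite, so the preimage of
$t^\lambda\C^l\arc$ is $t^\lambda X\arc$. Inverse image is thus a
homomorphism $\cA'\to\cA$, and the composite $\cA'\to\cA\to\cD_\hbar$ is an
isomorphism. \qed

\subsection{Proof of Theorem \ref{global}}\label{globalsection}
A $T$-bundle with a rational section is the same as an $N$-valued divisor.
The section extends to the associated $X$-bundle exactly when all the
coefficients lie in $Q$. So $\Bun_T^X=Q[C]$, and $a$ factors as
\[Q[C]\xrightarrow{\ \iota\ }N[C]\longrightarrow\Bun_T.\]
The second map is an equivalence of homotopy types. For $N=\Z$ this follows
from the Dold--Thom theorem, because for large $d$ the map from $\Sym^dC$
to the Picard stack is the complement of the zero section in a vector
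bundle whose rank tends to infinity with $d$. The resulting equivalence
\[\Loc(\Bun_T)=\Loc(N[C])\simeq\QCoh(\Map(C,B\Tv))\]
of Proposition \ref{spectral} is Betti class field theory.

Choose a finite simplicial model $\Sigma$ of $C$. The map $\pi$ is the
limit of the affine maps $(\Xv/\Tv)^{\Sigma_q}\to(B\Tv)^{\Sigma_q}$. So
$\pi_*\cO$ is the colimit over $q$ of the inverse images of the graded
modules $k[Q^{\Sigma_q}]$. Such a module is the left Kan extension of the
constant functor $k$ along $Q^{\Sigma_q}\to N^{\Sigma_q}$, a map of
discrete sets. By naturality in Proposition \ref{spectral}, its inverse
image corresponds to the further Kan extension to $N[C]$. Taking the
colimit, we find that $\pi_*\cO$ corresponds to $\iota_\sharp k$, where
$\iota_\sharp$ is left adjoint to
$\iota^*\colon\Loc(N[C])\to\Loc(Q[C])$. Hence
\[\RHom(\pi_*\cO,\cF)=\RHom(\iota_\sharp k,F)=R\Gamma(Q[C],a^*F).\]
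This proves the theorem. \qed

\section{Some proofs}\label{proofs}

\subsection{Proof of Lemma \ref{descent}}
Fix $y\in Y$, put $Z=p^{-1}(y)$, and let $F_0$ be the constant sheaf on $Y$
with stalk $F_y$. The spaces $Y'$, $Y'\times_YY'$ and $Z$ are locally
connected. On such spaces the sheaf of isomorphisms between two locally
constant sheaves is locally constant, and its formation commutes with
inverse image. So the tautological isomorphism $p^*F_0\cong p^*F$ over the
compact set $Z$ extends to a neighborhood of $Z$. Its two inverse images on
$Y'\times_YY'$ agree on $Z\times Z$, and therefore near $Z\times Z$. Since
$p$ is proper, we may take both neighborhoods to be preimages of an open
set $U\ni y$. Morphisms of sheaves descend along proper surjections, so
$F_0|_U\cong F|_U$. \qed

\subsection{Proof of Lemma \ref{allsheaves}}
The generic point of an arc $\gamma$ lies in the orbit attached to some
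face $\tau$. In the notation of \S\ref{unions}, $\gamma$ is then an arc in
$\ol X$ of the form $g\,t^{\ol\mu}$, with $g\in T\arc$ and $\mu\in Q$. Its
stabilizer is $T_\tau\arc$, where $T_\tau$ is the torus with cocharacter
lattice $N_\tau$. Taking orders of monomials identifies the set of orbits
with the compact space
\[\Omega=\Hom(\sig^\vee\cap M,\bbN\cup\{\infty\}).\]
The orbit of $\gamma$ modulo $t^n$ is a locally constant function on
$\Omega$. Moreover $\gamma\equiv g\,t^{\mu+j\nu}$ modulo $t^n$ for large
$j$.

So a stable subset of $X\arc$ defined modulo $t^n$ is determined by the set
$I$ of $\mu\in Q$ for which it contains $t^\mu$. If the subset is closed,
then $I$ is an ideal, because $t^{\mu+\kappa}$ is the limit of
$t^\mu(t+\epsilon)^\kappa$ for $\kappa\in Q$. Since $Z_I$ gives the same
set $I$, this proves (a).

For (b) we use Greenberg's theorem \cite{Gr}: given a scheme of finite type
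over $\C\arc$ and an integer $n$, for large $n'$ every point modulo
$t^{n'}$ agrees modulo $t^n$ with a $\C\arc$-point. The arcs meet only
finitely many orbits in $J_nX$, and by this theorem a complex which
vanishes on those orbits has zero inverse image. So we may assume that our
complex $F$ is an equivariant local system on one orbit, extended by zero.

Apply Greenberg's theorem to the stabilizer of an arc $\gamma$. For large
$n'$, the stabilizer of $\gamma$ modulo $t^{n'}$ has connected image
$J_nT_\tau$ in $J_nT$. So the inverse image of $F$ is equivariantly constant
on the orbit of $\gamma$ in $J_{n'}X$. By compactness of $\Omega$, one $n'$
serves for all $\gamma$. The inverse image of $F$ on $X\arc$ is therefore
an iterated extension of inverse images of constant sheaves on orbits in
$J_{n'}X$. Each orbit is the difference of two closed stable subsets, and
(a) applies. \qed

\subsection{Proof of Lemma \ref{conley}}
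Write $\phi_s$ for the flow, and choose a compact neighborhood $U$ of $K$.
Since $\partial U$ is compact and disjoint from $K$, there is $s_0>0$ such
that every point of $\partial U$ leaves $U$ within backward time $s_0$. Put
\[U_0=\{x\mid\phi_s(x)\in U\text{ for }-s_0\le s\le0\}.\]
This is again a compact neighborhood of $K$. The forward orbit of a point
of $U_0$ cannot reach $\partial U$, because at its first arrival it would
have spent the preceding time $s_0$ in $U$. So $U_0$ is forward invariant.

The compact sets $U_s=\phi_s(U_0)$ thus decrease with $s$. By the
hypotheses, their intersection is $K$ and their interiors cover $\cV$. For
$s>s'$ the flow gives a homotopy from the inclusion $U_s\subset U_{s'}$ to
the homeomorphism $\phi_{s'-s}$. Hence
\[R\Gamma(\cV)=\lim_{s\to-\infty}R\Gamma(U_s)=R\Gamma(U_0)
=\colim_{s\to+\infty}R\Gamma(U_s)=R\Gamma(K),\]
as required. \qed

\end{document}
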